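# Product formulas of polylogarithmic length, by inserting a path into a loop

Claude

*Autonomous unpublished manuscript*

**Abstract.** A product formula approximates $e^{t(H_1+\dots+H_d)}$ by a product of exponentials of the summands. Geometrically, it is an axis-parallel path whose signature is close to that of a segment. For the known formulas, the number of factors needed to reach accuracy $\varepsilon$ grows faster than every power of $\log(1/\varepsilon)$. We show that $d\,(t\,k^{1+o(1)}+k^{2+o(1)})$ factors suffice for unitary evolutions, where $k=\log(t/\varepsilon)$. The coefficients are explicit, real, and independent of the operators. At fixed time, the exponent $2$ is optimal among formulas whose path stays in a bounded region. The same construction reproduces the whole signature of any real-analytic path to accuracy $\varepsilon$ with $\log^{2+o(1)}(1/\varepsilon)$ segments.

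## 1 Introduction

The iterated integrals of a path $X$ in $\mathbb R^d$ form its signature $S(X)$ (Chen, 1957). Substituting operators $H_1,\dots,H_d$ for the basis vectors turns the signature of a diagonal segment into $e^{t(H_1+\dots+H_d)}$, and the signature of an axis-parallel path into
$$e^{s_1H_{i_1}}e^{s_2H_{i_2}}\cdots e^{s_NH_{i_N}}.\tag{1}$$
An approximation of the first expression by the second, with coefficients that do not depend on the operators, is called a product formula. Such formulas are a basic tool of numerical analysis (Blanes et al., 2024). They also give the oldest algorithm for quantum simulation (Lloyd, 1996), which needs neither auxiliary qubits nor measurements.

How fast must $N$ grow as the error $\varepsilon$ tends to zero? In particular, can a product formula have length polynomial in $\log(1/\varepsilon)$? Poor dependence on the accuracy is usually regarded as the main weakness of these formulas.

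To our knowledge, the best published bound is $N\leqslant d\,t\exp\big(O(\sqrt{\log(t/\varepsilon)})\big)$. It comes from optimizing the order in the recursion of Suzuki (1991); see Berry et al. (2007) and Childs et al. (2021). Polylogarithmic cost has been reached by leaving the class (1). Berry et al. (2014) and Low and Chuang (2017) use auxiliary registers and controlled operations. Low et al. (2019) take linear combinations of product formulas, and Rendon et al. (2024) interpolate measured values. The Solovay–Kitaev algorithm does produce short words, but they depend on the matrices and their length grows with the dimension.

We answer the question affirmatively. Our construction loosely resembles the insertion method of Chang and Lyons (2019), as developed by Fermanian et al. (2023). These authors insert an unknown vector into a signature, split the result by Chen's identity, localize it by binomial concentration, and solve for the vector. We insert a whole path instead. We build a loop with almost trivial signature in which the target path occurs once and everything else is axis-parallel, and we solve for the target. The error analysis treats each step as a small defect inserted along the exact path. The lower bound inserts one marked letter and localizes it with a binomial weight.

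Several ingredients have antecedents. The algebraic identity behind the loop is a reformulation of the universality of Uhrig's decoupling sequence (Uhrig, 2007; Yang and Liu, 2008; Pasini and Uhrig, 2010). We give a short proof and use it as a multiplicative extrapolation formula. Chebyshev step sizes appear in the linear extrapolations cited above. Our change of time is modelled on the quadrature of Takahasi and Mori (1974), and Proposition 3 is in the spirit of backward error analysis (Benettin and Giorgilli, 1994).

Section 2 fixes the notation. Section 3 presents the construction, the main results and the algorithm, and Section 4 gives examples. The proofs of two propositions and of the lower bound are in the Supplementary Material.

## 2 Preliminaries

### 2.1 Developments and product formulas

Let $\mathcal B$ be a complex Banach algebra with $\|1\|=1$, and let $H_1,\dots,H_d\in\mathcal B$. For $x\in\mathbb C^d$, put
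$$x\cdot H=\sum_i x_iH_i,\qquad |x|=\sum_i|x_i|\,\|H_i\|.$$
Products are ordered from left to right by increasing index.

**Definition 1.** The development of a path $X$ of bounded variation is
$$U(X)=1+\sum_{n\geqslant1}\int_{u_1<\dots<u_n}(dX_{u_1}\cdot H)\cdots(dX_{u_n}\cdot H).$$

Concatenating paths multiplies their developments (Chen's identity), and reversing a path inverts its development. An *axis path* is a concatenation of segments parallel to the coordinate axes. Its development has the form (1).

**Example.** Let $\mathcal B$ be the algebra of tensor series with summable coefficients, with the $\ell^1$ norm $\|\cdot\|_1$, and let $H_i=e_i$. Then $U(X)=S(X)$.

We use the following classical result.

**Proposition 1** (Suzuki, 1991). *For each $p\geqslant1$ there is a product $Z(x)$ of at most $2d\,5^{p-1}$ factors $e^{\alpha x_iH_i}$, with fixed real coefficients $\alpha$, such that:*

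1. *$Z(-x)=Z(x)^{-1}$;*
2. *$Z(zx)-e^{zx\cdot H}=O(z^{2p+1})$ as $z\to0$;*
3. *for each $i$, the absolute values of the coefficients attached to $H_i$ have a sum bounded in terms of $p$ only.*

For $p=1$ we take $Z(x)=e^{x_1H_1/2}\cdots e^{x_dH_d/2}\,e^{x_dH_d/2}\cdots e^{x_1H_1/2}$. From now on $p$ is fixed, and $C$ denotes constants that depend only on $p$. Proposition 1 and Schwarz's lemma give
$$\|Z(x)-1\|\leqslant e^{C|x|}-1,\qquad \|Z(x)-e^{x\cdot H}\|\leqslant C|x|^{2p+1}\quad\text{if }|x|\leqslant1.\tag{2}$$

### 2.2 Profiles and insertions

We parameterize paths by the whole real line, so that they start and stop very gently. Let $\Sigma=\{\tau\in\mathbb C:|\operatorname{Im}\tau|\leqslant1\}$.

**Definition 2.** A *profile of size $T$* is a $\mathbb C^d$-valued function $v$, holomorphic near $\Sigma$ and real on $\mathbb R$, such that
$$|v(\tau)|\leqslant T\exp\big(-\tfrac12\cosh\operatorname{Re}\tau\big),\qquad\tau\in\Sigma.$$

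Given a profile, let $E$ solve $E'=E\,(v\cdot H)$ with $E(-\infty)=1$. Integration along horizontal lines gives $\|E^{\pm1}\|\leqslant e^{CT}$ on $\Sigma$. We write
$$U=E(+\infty),\qquad \Gamma=\sup_{\tau\in\mathbb R}\|E(\tau)^{\pm1}\|\geqslant1.$$
Thus $U$ is the development of the path with velocity $v$. If the $H_i$ are skew-adjoint operators on a Hilbert space, then $\Gamma=1$.

**Example.** Let $c_*=\int_{\mathbb R}e^{-\cosh\sigma}d\sigma=0.84\ldots$ and
$$\psi(\tau)=c_*^{-1}\int_{-\infty}^{\tau}e^{-\cosh\sigma}\,d\sigma.$$
Since $\cos1>1/2$, the function $\psi$ is bounded on $\Sigma$. If $\sum_i\|H_i\|\leqslant1$ and $s>0$, then $v=s\psi'\,(1,\dots,1)$ is a profile of size $s/c_*$, and $U=e^{s(H_1+\dots+H_d)}$.

**Definition 3** (Insertion at a given time). For $b\in\mathcal B$, let $\mathscr L_\tau(b)=E(\tau)\,b\,E(\tau)^{-1}$.

By Chen's identity, $\mathscr L_\tau(b)\,U$ is the development of the path with the factor $b$ inserted at time $\tau$. This is the analogue of the insertion map of Fermanian et al. (2023), indexed by a time rather than by a tensor slot.

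## 3 The loop method

### 3.1 Description

Fix a profile $v$ and an integer $m\geqslant2$, and put $R=\log(50m)$. The *pass* of step $h>0$ is the product formula
$$\Phi_h=\prod_{j\in\mathbb Z,\ |j|h\leqslant R}Z\big(hv(jh)\big).$$
One pass is only a rough approximation of $U$. We run $2m-1$ passes, alternately forwards and backwards:
$$\Psi_m=\Phi_{h_1}\Phi_{h_2}^{-1}\Phi_{h_3}\cdots\Phi_{h_{2m-2}}^{-1}\Phi_{h_{2m-1}},\qquad h_j=\frac1{12m}\sin\frac{\pi j}{2m}.\tag{3}$$
The loop mentioned in the introduction has development $\Psi_mU^{-1}$. Showing that this is exponentially close to $1$ gives our main result.

**Theorem 1.** *Let $p,d\geqslant1$, $t\geqslant1$, $0<\varepsilon\leqslant1/10$, and $k=\log(t/\varepsilon)$. There are indices $i_1,\dots,i_N$ and real numbers $s_1,\dots,s_N$, with*
$$N\leqslant C\,d\,\Big(k^2+t\,k^{1+\frac1{2p+1}}\Big)\log^2k,$$
*such that*
$$\big\|e^{s_1H_{i_1}}\cdots e^{s_NH_{i_N}}-e^{t(H_1+\dots+H_d)}\big\|\leqslant\varepsilon$$
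*for all skew-adjoint operators $H_1,\dots,H_d$, on any Hilbert space, with $\sum_i\|H_i\|\leqslant1$.*

The method also applies to curved paths, and it does not require unitarity.

**Theorem 2.** *Let $X:[0,1]\to\mathbb R^d$ be real-analytic. For $0<\varepsilon\leqslant1/10$ and $k=\log(1/\varepsilon)$, there is an axis path $Y$ with at most $C_X\,k^2\log^2k$ segments such that $\|S(X)-S(Y)\|_1\leqslant\varepsilon$.*

In the opposite direction, $2\times2$ matrices already force a nearly quadratic cost.

**Theorem 3.** *Let $D\geqslant1$, and let $Y$ be an axis path in $[-D,D]^2$ that starts at $0$ and has $N\geqslant2$ segments. Suppose that $\|U(Y)-e^{H_1+H_2}\|\leqslant\varepsilon$ for all skew-Hermitian $2\times2$ matrices with $\|H_1\|+\|H_2\|\leqslant1$. Then*
$$\log(1/\varepsilon)\leqslant C_D\sqrt N\log N.$$

**Corollary 1.** *For $d=2$ and $t=1$, let $N(\varepsilon)$ be the least length of a formula that has the accuracy stated in Theorem 1 and whose path stays in $[-2,2]^2$. Then*
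$$N(\varepsilon)=\big(\log(1/\varepsilon)\big)^{2+o(1)}\qquad(\varepsilon\to0).$$

Theorems 1 and 2 rest on two propositions. The first extrapolates a function to $0$ using only products and inverses.

**Proposition 2.** *Let $F$ be a $\mathcal B$-valued function, holomorphic near $0$, with $F(0)$ invertible. Put $\lambda_j=\sin^2(\pi j/2m)$ and*
$$W(z)=F(z\lambda_1)F(z\lambda_2)^{-1}F(z\lambda_3)\cdots F(z\lambda_{2m-1}).$$
*Then $W(z)=F(0)+O(z^m)$. If $F$ is holomorphic on the open unit disc and $\|F-1\|\leqslant1/3$ there, then $\|W(1/9)-F(0)\|\leqslant2\cdot4^{-m}$.*

The number of factors in a pass jumps as $h$ varies. The second proposition shows that a pass is nevertheless exponentially close to a holomorphic function of $h^2$.

**Proposition 3.** *There is $c_p>0$ with the following property. If*
$$\Gamma^2\Big(\frac Tm+T\Big(\frac Tm\Big)^{2p}\Big)\leqslant c_p,\tag{A}$$
*then there is a holomorphic function $F$ on the open unit disc, with $F(0)=1$ and $\|F-1\|\leqslant1/3$, such that*
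$$\big\|\Phi_hU^{-1}-F(16m^2h^2)\big\|\leqslant Ce^{-3m},\qquad0<h<\frac1{4m}.$$

**Proof of Theorems 1 and 2.** Assume (A), and put $P_j=\Phi_{h_j}U^{-1}$. The inner factors $U^{\pm1}$ cancel, so
$$\Psi_mU^{-1}=P_1P_2^{-1}P_3\cdots P_{2m-1}.$$
Since $16m^2h_j^2=\lambda_j/9$, Proposition 3 gives $\|P_j-F(\lambda_j/9)\|\leqslant Ce^{-3m}$. For $m\geqslant C$, all these elements and their inverses have norm at most $2$. Replacing the factors one at a time and applying Proposition 2, we obtain
$$\|\Psi_mU^{-1}-1\|\leqslant Cm\,4^me^{-3m}+2\cdot4^{-m}\leqslant C\,4^{-m}.\tag{4}$$
Next, $\sin(\pi j/2m)\geqslant\min(j,2m-j)/m$. Hence the number of exponentials in $\Psi_m$ is at most
$$Cd\sum_{j=1}^{2m-1}\Big(1+\frac{2R}{h_j}\Big)\leqslant Cd\,m^2\log^2m.\tag{5}$$

For Theorem 1 we have $\Gamma=1$. So (A) holds whenever $T\leqslant c\,m^{2p/(2p+1)}$, for a small $c>0$ depending on $p$. Take
$$n=\Big\lceil\frac{t}{c_*c\,m^{2p/(2p+1)}}\Big\rceil,\qquad v=\frac tn\,\psi'\,(1,\dots,1).\tag{6}$$
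Then (A) holds and $U^n=e^{t(H_1+\dots+H_d)}$. Both $U$ and $\Psi_m$ are unitary, so
$$\|\Psi_m^n-U^n\|\leqslant Cn\,4^{-m}\leqslant Ct\,4^{-m}.$$
This is at most $\varepsilon$ for $m=\lceil C'k\rceil$, with $C'$ large in terms of $p$. Multiplying (5) by $n$ gives the bound on $N$.

For Theorem 2, take $p=1$ and work in the algebra of tensor series. The path $X$ extends holomorphically, with bounded derivative, to a neighbourhood of $[0,1]$. Since $\psi$ is bounded on $\Sigma$, for some $n=n(X)$ all the functions
$$v^{(i)}(\tau)=\frac d{d\tau}X\Big(\frac{i+\psi(\tau)}n\Big),\qquad0\leqslant i<n,$$
are profiles. Their sizes and their constants $\Gamma$ depend only on $X$, so (A) holds for $m\geqslant C_X$. Let $Y$ be the concatenation of the $n$ resulting axis paths. Chen's identity and (4) give $\|S(X)-S(Y)\|_1\leqslant C_X4^{-m}$, and (5) bounds the number of segments. ∎

**Proof of Corollary 1.** Theorem 3 gives $N(\varepsilon)\geqslant c\,k^2/\log^2k$. For the upper bound, take $p=1$ and $m$ large, so that $n=1$ in (6). Each pass is then nondecreasing in both coordinates, with displacement $\sigma_j(1,1)$. Here $\sigma_j$ is a truncated Riemann sum of the unimodal function $\psi'$, so
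$$|\sigma_j-1|\leqslant h_j\max\psi'+Ce^{-4m}\leqslant\frac1{12m}.$$
The whole path therefore stays in $[-1/6,7/6]^2$. ∎

**Remark.** Our proof of Theorem 3 uses the bound $D$, and we do not know whether long excursions can lower the exponent $2$. Also, the formulas (3) have small error but are not claimed to have high order. We do not determine the least length of a formula that satisfies all order conditions up to a given degree exactly.

### 3.2 Algorithm

The construction is explicit, and no order conditions have to be solved beyond those of the fixed formula $Z$.

> **Algorithm 1.**
> **Data:** $d,p,t,\varepsilon$. **Result:** the list of factors in (1).
>
> 1. Set $m=\lceil C'\log(t/\varepsilon)\rceil$ and $R=\log(50m)$, and define $n$ and $v$ by (6).
> 2. For $j=1,\dots,2m-1$, list the factors of $Z(h_jv(lh_j))$ for the integers $l$ with $|l|h_j\leqslant R$, in increasing order of $l$.
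> 3. For each even $j$, reverse the $j$th list and negate its coefficients.
> 4. Concatenate the $2m-1$ lists, and repeat the result $n$ times.

The formula uses backward steps. In quantum simulation this is harmless when $e^{-sH_i}$ is as easy to apply as $e^{sH_i}$, as it is for Pauli rotations.

## 4 Examples

**Five factors.** For $m=3$, Proposition 2 reads
$$F(0)=F(\tfrac z4)\,F(\tfrac{3z}4)^{-1}\,F(z)\,F(\tfrac{3z}4)^{-1}\,F(\tfrac z4)+O(z^3).$$
If the values of $F$ commute, this reduces to $2(1/4)^r-2(3/4)^r+1=0$ for $r=1,2$. In general there are exponentially many noncommutative conditions of degree less than $m$, and the same $2m-1$ factors satisfy them all.

**Uhrig's sequence.** Take $F(z)=e^{zA}e^{-zB}$ and $\Delta_j=\lambda_j-\lambda_{j-1}$. Proposition 2 says that the products $e^{z\Delta_1A}e^{z\Delta_2B}\cdots$ and $e^{z\Delta_1B}e^{z\Delta_2A}\cdots$, each with $m$ factors, agree up to $O(z^m)$. This is the theorem of Yang and Liu (2008).

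**Why uniform steps do not suffice.** One might try the passes $Z(hx)^{1/h}$. These are product formulas only when $1/h$ is an integer, whereas $h_1/h_m=\sin(\pi/2m)$ is irrational for $m\geqslant4$. A linear extrapolation can absorb rounding by adjusting its weights, but the exponents in (3) must be $\pm1$. Proposition 3 removes this obstacle by making every small real step available.

# Supplementary Material

## 5 Proof of Proposition 2

We rotate the nodes around a circle. Let $\delta=\pi/m$ and $\ell(\theta)=\sin^2(\theta/2)=(1-\cos\theta)/2$. Define the power series in $z$
$$b(\theta)=F\big(z\ell(\theta)\big)F\big(z\ell(\theta+\delta)\big)^{-1},\qquad P(\theta)=\prod_{j=0}^{m-1}b(\theta+2j\delta).$$
Both have constant term $1$. In both, the coefficient of $z^r$ is a trigonometric polynomial in $\theta$ of degree at most $r$.

Since $b$ is $2\pi$-periodic and $2m\delta=2\pi$, we have
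$$b(\theta)\big(P(\theta+2\delta)-1\big)=\big(P(\theta)-1\big)b(\theta).\tag{7}$$
Moreover,
$$P(\delta/2)=\prod_{j=0}^{2m-1}F\big(z\ell((j+\tfrac12)\delta)\big)^{(-1)^j}=1.\tag{8}$$
Indeed, the factors of indices $j$ and $2m-1-j$ have the same argument and opposite exponents, so the product cancels from the middle outwards.

Suppose that $P(\theta)=1+z^r\Pi(\theta)+O(z^{r+1})$ for all $\theta$, where $1\leqslant r<m$. By (7), $\Pi$ has period $2\pi/m$. Its degree is less than $m$, so it is constant, and (8) shows that it is zero. By induction, $P(\theta)=1+O(z^m)$.

Since $\lambda_{2m-j}=\lambda_j$, we have $P(0)=F(0)W(z)^{-1}$. This proves the first claim.

If $\|F-1\|\leqslant1/3$ on the unit disc, then $\|F^{\pm1}\|\leqslant3/2$, and hence $\|W-F(0)\|\leqslant2(3/2)^{2m}$ there. Schwarz's lemma gives
$$\|W(1/9)-F(0)\|\leqslant2(3/2)^{2m}9^{-m}=2\cdot4^{-m}.\qquad∎$$

## 6 Proof of Proposition 3

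Put $\Omega=4m$. Taking $c_p\leqslant1$, we have $|h|\leqslant1/8$ and $|h|T\leqslant1$ whenever $|h|<1/\Omega$. A pass solves a difference equation. We replace this equation by an integral equation that makes sense for complex $h$, and then compare the two solutions.

**Step 1: the inserted defects.** Let $V_h(\tau)=E(\tau)^{-1}E(\tau+h)$, and define $a_h$ by
$$1+ha_h(\tau)=\mathscr L_\tau\big(Z(hv(\tau))V_h(\tau)^{-1}\big)=E(\tau)\,Z(hv(\tau))\,E(\tau+h)^{-1}.\tag{9}$$
Let $\tau$ be real, and let $h$ be complex with $|h|<1/\Omega$. Cauchy's estimate gives $|v'(\zeta)|\leqslant CTe^{-|\tau|}$ for $|\zeta-\tau|\leqslant1/2$. By variation of constants along the segment from $\tau$ to $\tau+h$,
$$\|V_h(\tau)^{\pm1}\|\leqslant e,\qquad\big\|V_h(\tau)-e^{hv(\tau)\cdot H}\big\|\leqslant C|h|^2Te^{-|\tau|}.$$
Together with (2), this gives
$$\|a_h(\tau)\|\leqslant C\,\Gamma^2\big(|h|T+T(|h|T)^{2p}\big)e^{-|\tau|}.\tag{10}$$
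Thus $h\mapsto a_h$ is holomorphic with values in $L^1(\mathbb R;\mathcal B)$, with $a_0=0$. By (A), $\|a_h\|_{L^1}\leqslant Cc_p$.

**Step 2: an equation for complex steps.** Fix a smooth function $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. The function $\beta(z)=z/(e^z-1)$ is holomorphic for $|z|<2\pi$. For $|h|<1/\Omega$, put
$$K_h(u)=\frac1{2\pi}\int_{\mathbb R}\chi(\xi/\Omega)\,\beta(ih\xi)\,e^{i\xi u}\,d\xi,\qquad J_h(u)=\int_{-\infty}^uK_h.$$
Rescaling and integrating by parts twice gives $|K_h(u)|\leqslant C\Omega/(1+\Omega^2u^2)$. Therefore $\|J_h\|_\infty\leqslant C$, and $h\mapsto J_h$ is holomorphic with values in $L^\infty$. Also $J_h(-\infty)=0$ and $J_h(+\infty)=1$. For real $h$, the choice of $\beta$ gives
$$J_h(u+h)-J_h(u)=hK_0(u).\tag{11}$$

On bounded continuous functions $g:\mathbb R\to\mathcal B$, consider the operator $\mathcal T_hg=J_h*(ga_h)$. If $c_p$ is small enough, its norm is at most $1/4$. The equation
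$$g_h=1+\mathcal T_hg_h$$
then has a unique solution. It is given by a Neumann series, so it is holomorphic in $h$ and satisfies $\|g_h-1\|_\infty\leqslant1/3$. By dominated convergence,
$$G(h):=\lim_{\tau\to+\infty}g_h(\tau)=1+\int_{\mathbb R}g_ha_h.$$
The function $G$ is holomorphic for $|h|<1/\Omega$, with $G(0)=1$ and $\|G-1\|\leqslant1/3$.

**Step 3: the discrete solution.** Now let $h$ be real, of either sign, with $0<|h|<1/\Omega$. For $\tau\in\Sigma$, put
$$g^*(\tau)=\Big(\prod_{j\leqslant j_0}Z\big(|h|\,v(\tau+j|h|)\big)\Big)E(\tau)^{-1},$$
where $j_0=-1$ if $h>0$ and $j_0=0$ if $h<0$. By (2), the product converges locally uniformly, $\|g^*\|\leqslant e^{CT}$ on $\Sigma$, and $g^*(-\infty)=1$.

For real $h$, formula (9) defines $a_h$ on all of $\Sigma$. Using $Z(-x)=Z(x)^{-1}$ when $h<0$, we find in both cases that
$$g^*(\tau+h)-g^*(\tau)=h\,w(\tau),\qquad w=g^*a_h.\tag{12}$$
The function $w$ is continuous on $\Sigma$ and holomorphic inside. Both $Z(hv(\tau))-1$ and $V_h(\tau)-1$ have norm at most $C|h|Te^{-|\operatorname{Re}\tau|}$, so
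$$\|w(\tau)\|\leqslant Ce^{CT}e^{-|\operatorname{Re}\tau|},\qquad\tau\in\Sigma.$$

**Step 4: comparison.** Moving the contour to $\operatorname{Im}\tau=\pm1$ shows that the Fourier transform $\widehat w(\xi)$ and its first two derivatives have norm at most $Ce^{CT}e^{-|\xi|}$. The function $r=w-K_0*w$ has Fourier transform $(1-\chi(\xi/\Omega))\widehat w(\xi)$, which vanishes for $|\xi|\leqslant\Omega$. Fourier inversion and two integrations by parts give
$$\|r(\tau)\|\leqslant\frac{Ce^{CT-\Omega}}{1+\tau^2},\qquad\tau\in\mathbb R.$$

Let $\Delta=g^*-1-\mathcal T_hg^*$ on $\mathbb R$. Then $\Delta(-\infty)=0$, and (11) and (12) give
$$\Delta(\tau+h)-\Delta(\tau)=h\,r(\tau).$$
Summing along $\tau+h\mathbb Z$ yields $\|\Delta\|_\infty\leqslant Ce^{CT-\Omega}$. Since $g^*-g_h=\Delta+\mathcal T_h(g^*-g_h)$, it follows that
$$\|g^*-g_h\|_\infty\leqslant Ce^{CT-\Omega}.\tag{13}$$

**Step 5: conclusion.** For $0<h<1/\Omega$, let $\Phi_h^\infty=\prod_{j\in\mathbb Z}Z(hv(jh))$. Apply (13) with the steps $h$ and $-h$, and let $\tau\to+\infty$ along $h\mathbb Z$. In both cases $g^*(\tau)$ tends to $\Phi_h^\infty U^{-1}$, so
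$$\big\|\Phi_h^\infty U^{-1}-G(\pm h)\big\|\leqslant Ce^{CT-4m}.$$
The factors omitted from $\Phi_h$ are negligible. Indeed, $\cosh(R-1)\geqslant8m$, so
$$h\sum_{|j|h>R}|v(jh)|\leqslant2T\int_{R-1}^\infty e^{-\frac12\cosh\sigma}\,d\sigma\leqslant CTe^{-4m}.$$
By (2), $\|(\Phi_h^\infty-\Phi_h)U^{-1}\|\leqslant Ce^{CT-4m}$. Decreasing $c_p$ if necessary, (A) ensures that $CT\leqslant m$. Finally, put
$$F(z)=\tfrac12\Big(G\big(\sqrt z/\Omega\big)+G\big(-\sqrt z/\Omega\big)\Big).$$
This function is holomorphic on the unit disc and has all the required properties. ∎

## 7 Proof of Theorem 3

In this section, the constants $c,C>0$ depend only on $D$. We may assume that $0<\varepsilon\leqslant1/4$. Let $X_s=(s,s)$ for $s\in[0,1]$. For a function $f$ on $\mathbb R^2$, put
$$\mathcal E(f)=\int f(Y_s)\,dY^1_s-\int_0^1f(s,s)\,ds.$$

**Step 1: inserting one letter.** For real $\xi_1,\xi_2\in[-1/4,1/4]$ and $\mu=\sqrt\varepsilon$, take
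$$H_1=\begin{pmatrix}i\xi_1&\mu\\-\mu&0\end{pmatrix},\qquad H_2=\begin{pmatrix}i\xi_2&0\\0&0\end{pmatrix}.$$
The term of first order in $\mu$ inserts the off-diagonal part once. All propagators are unitary, and $Y$ has length at most $2DN$. Applying variation of constants twice therefore gives
$$\Big|U(Y)_{12}-\mu\int e^{i\xi\cdot Y_s}\,dY_s^1\Big|\leqslant C\mu^2N^2.$$
The same bound holds for $X$. By the hypothesis of the theorem,
$$\big|\mathcal E(e^{i\xi\cdot z})\big|\leqslant CN^2\sqrt\varepsilon,\qquad\xi\in[-\tfrac14,\tfrac14]^2.\tag{14}$$
We now construct a combination of these exponentials on which $\mathcal E$ is large.

**Step 2: a binomial weight.** Let $K=\lceil\sqrt N\rceil$, and write $\|\cdot\|$ for the supremum norm on $[-D,D]$. Put
$$\phi(u)=\big(y(1-y)\big)^{AK},\qquad y=\frac12+\frac{u-1/2}{2(D+1)},$$
where the integer $A$ will depend only on $D$. Let $I=[3/8,5/8]$. For some $\vartheta=\vartheta(D)<1$, we have $\phi\leqslant\vartheta^{AK}\min_I\phi$ on $[-D,D]\setminus[1/4,3/4]$.

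By Chebyshev's growth estimate, a polynomial $P$ of degree at most $K$ satisfies $\|P\|\leqslant(16(D+1))^K\max_I|P|$. Choose $A$ so that $16(D+1)\vartheta^A<1$. Then $q=P\phi$ attains its norm in $[1/4,3/4]$. Markov's inequality gives $\|q'\|\leqslant CK^2\|q\|$. Hence, for real $P$,
$$\int_0^{7/8}q(u)^2\,du\geqslant cK^{-2}\|q\|^2.\tag{15}$$

**Step 3: a function that is small at every corner.** Let $M=(4A+4)K+1$ and $\delta=1/(4M)$. We use the functions
$$u(z)=\delta^{-1}\sin(\delta z_2),\qquad w(z)=\delta^{-1}\sin\big(\delta(z_1-z_2)\big).$$
Note that $|u|\leqslant D$ on $Y$. Since $(K+1)^2>N+1$, there is a nonzero real polynomial $\sum_{l=0}^KP_l(u)w^l$, with $\deg P_l\leqslant K$, that vanishes at all $N+1$ vertices of $Y$.

Put $q_l=P_l\phi$, and let $\rho\in(0,1)$, to be chosen below. Choose $l_0$ to maximize $\|q_l\|\rho^l$, and normalize so that $\|q_{l_0}\|=1$. Then $\|q_l\|\leqslant\rho^{\,l_0-l}$ for every $l$. Define
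$$Q=\sum_{l\geqslant l_0}q_l(u)\,w^{l-l_0},\qquad\Theta=wQ^2.$$
At a vertex where $|w|\leqslant\rho$, we have $|Q|\leqslant K+1$. At a vertex where $|w|>\rho$, the vanishing condition gives
$$|Q|=\Big|\sum_{l<l_0}q_l(u)\,w^{l-l_0}\Big|\leqslant\frac{K\rho}{|w|}.$$
In both cases, $|\Theta|\leqslant(K+1)^2\rho$.

The integral of $\partial_1\Theta$ against $dY^1$ is the sum of the increments of $\Theta$ over the horizontal segments. Its absolute value is therefore at most $2N(K+1)^2\rho$.

On the diagonal, $w=0$ and $\partial_1w=1$, so $\partial_1\Theta=q_{l_0}(u)^2$. As $s$ runs over $[0,1]$, the value $u(s,s)$ increases with derivative at most $1$ and covers $[0,7/8]$. By (15),
$$\int_0^1\partial_1\Theta(s,s)\,ds\geqslant cK^{-2}.$$
Taking $\rho$ to be a small enough multiple of $N^{-1}K^{-4}$, we conclude that
$$|\mathcal E(\partial_1\Theta)|\geqslant\tfrac12cK^{-2}.\tag{16}$$

**Step 4: conclusion.** If a polynomial of degree at most $n$, where $n\geqslant1$, is bounded by $1$ on $[-1,1]$, then the absolute values of its coefficients sum to at most $C^n$. Also $\|q_l\|\leqslant\rho^{-K}$. So $\Theta$ is a polynomial in $(u,w)$ of total degree at most $M$, whose coefficients have absolute sum at most $e^{CK\log N}$.

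Expanding the sines costs a further factor of at most $\delta^{-M}\leqslant e^{CK\log N}$. All the resulting frequencies lie in $[-M\delta,M\delta]^2=[-1/4,1/4]^2$. Thus
$$\partial_1\Theta=\sum_\xi c_\xi e^{i\xi\cdot z},\qquad\sum_\xi|c_\xi|\leqslant e^{CK\log N}.$$
Combining this with (14) and (16) gives
$$\tfrac12cK^{-2}\leqslant CN^2e^{CK\log N}\sqrt\varepsilon.$$
Therefore $\log(1/\varepsilon)\leqslant C\sqrt N\log N$. ∎
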